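\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed,enumitem,geometry,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\bits}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\negl}{\mathsf{negl}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Fake}{\mathsf{Fake}}
\newcommand{\HGen}{\mathsf{HE.Gen}}
\newcommand{\HEnc}{\mathsf{HE.Enc}}
\newcommand{\HDec}{\mathsf{HE.Dec}}
\newcommand{\HEval}{\mathsf{HE.Eval}}
\newcommand{\TGen}{\mathsf{TGen}}
\newcommand{\Mark}{\mathsf{Mark}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Pat}{\mathsf{Pat}}
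\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Comp}{\mathsf{Comp}}
\newcommand{\PK}{\mathsf{PK}}
\newcommand{\SK}{\mathsf{SK}}
\newcommand{\pk}{\mathsf{pk}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\tk}{\mathsf{tk}}
\newcommand{\td}{\mathsf{td}}

\begin{document}
\title{Deniable Encryption without Obfuscation, or: How to Lie by Counting Down}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a sender who has published a ciphertext and is then forced to hand over her message and her random coins. An encryption scheme is \emph{sender-deniable} if she can answer with any message she likes, together with coins that look honest. The notion was introduced by Canetti, Dwork, Naor and Ostrovsky in 1997. Polynomial-time public-key schemes with negligible detection probability have so far been known only from obfuscation. Under learning with errors (LWE), detection probability $\delta$ has required encryption time polynomial in $1/\delta$.

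We construct sender-deniable public-key encryption with negligible detection probability from the polynomial hardness of LWE with a polynomial modulus. All algorithms run in polynomial time, and no setup or circular-security assumption is needed. The scheme can also be made leveled fully homomorphic, which answers a question of Agrawal, Goldwasser and Mossel. A variant gives sender-deniable encryption from the quasi-polynomial hardness of any one of decisional Diffie--Hellman, quadratic residuosity and composite residuosity. In our construction the sender's coins hold a counter of super-polynomial range, and a lie decreases this counter by one.
\end{abstract}

\section{Introduction}

Encryption hides a message from an eavesdropper, but it usually also binds the sender to that message. A coercer who has recorded the ciphertext can demand the plaintext and the coins, encrypt again, and compare. For example, a voter who casts an encrypted ballot is left holding a receipt for her vote. Deniable encryption~\cite{CDNO97} removes the receipt: the sender can compute fake coins that explain her ciphertext as an honest encryption of any other message.

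One would like the coercer's advantage in detecting a lie to be negligible, like any other advantage in cryptography. The original construction reaches detection probability $\delta$ with ciphertexts of length proportional to $1/\delta$. Sahai and Waters~\cite{SW14} obtained negligible detection probability from indistinguishability obfuscation (iO). Agrawal, Goldwasser and Mossel~\cite{AGM21} used LWE to make the ciphertext length independent of $\delta$. Their encryption time is still polynomial in $1/\delta$, and they left its improvement open. This paper addresses the remaining question: \emph{Can polynomial-time encryption with negligible detection probability be based on LWE, or on another standard assumption that is not known to give obfuscation?}

\subsection{Our contributions}

We show that it can. To explain the construction, we first recall where the factor $1/\delta$ comes from.

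The basic tool of~\cite{CDNO97} is a \emph{translucent set}. Anyone can sample a \emph{marked} string. The receiver recognizes marked strings using a trapdoor, and to everyone else they look like uniformly random, or \emph{blank}, strings. A sender can thus claim that a marked string was blank, but she cannot claim the opposite. In the parity scheme of~\cite{CDNO97} she sends $N$ strings and marks the first $J$, where $J$ is random subject to its parity being the message. To lie, she claims to have marked $J-1$. The distributions of $J$ and $J-1$ are at distance $O(1/N)$. The counter $J$ is written in unary, so a negligible distance costs super-polynomial time.

A first attempt is to write $J$ in binary, with one string per digit. This fails at the first borrow. Passing from $1000$ to $0111$ requires the sender to explain three blank strings as marked.

A second attempt is to hide the low digits inside the high ones. Translucent sets give a \emph{flexibly} deniable encryption~\cite{CDNO97}. Such a scheme has two modes, and a ciphertext made in mode~$1$ can be explained as an encryption of any string in mode~$0$. Suppose that we encrypt $d$ times in succession, and regard the $d$ modes as the digits of $J$, with the innermost digit least significant. When the sender turns a digit from $1$ to $0$, she may replace everything inside that layer. In particular, she may substitute a freshly generated ciphertext whose digits really are all $1$. So borrowing now works. However, each layer multiplies the length by a polynomial factor, and the cost is again exponential in $d$.

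\textbf{Counter encryption.}
We repair the second attempt by compressing after every layer. The public key contains a homomorphic encryption of the receiver's secrets, and the sender uses it to decrypt her own long ciphertext homomorphically. Compression is a public computation on the long ciphertext. Hence any explanation of the long ciphertext also explains the short one.

\begin{definition}[Counter encryption (informal)]
To encrypt $m$, choose random bits $j_1,\ldots,j_d$ and set $c_0=m$. For $k=1,\ldots,d$, encrypt $c_{k-1}$ in mode $j_k$ and compress the result to obtain $c_k$. Output $c_d$.
\end{definition}

To claim that the message was $m'$, the sender finds the first level $a$ with $j_a=1$. She runs levels $1,\ldots,a-1$ afresh on $m'$, all in mode~$1$. She explains her real level-$a$ ciphertext as a mode-$0$ encryption of the result, and she opens the later levels truthfully. This subtracts one from a uniformly random $d$-bit number, and it fails only when that number is zero. The resulting scheme has the following properties.

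\begin{enumerate}[leftmargin=*]
\item \emph{Efficiency}: Detection probability $\delta+\negl(\lambda)$ needs only $\lceil\log(1/\delta)\rceil$ levels, each of fixed polynomial cost.
\item \emph{One encryption algorithm}: The sender encrypts in the same way whether or not she intends to lie.
\item \emph{No planning}: The fake message is an arbitrary string of the right length, and it is not needed at encryption time.
\item \emph{Homomorphism}: The output is an ordinary ciphertext of a fully homomorphic encryption (FHE) scheme.
\end{enumerate}

\begin{theorem}[Informal]
Sender-deniable public-key encryption with negligible detection probability exists under the polynomial hardness of LWE. It also exists under the quasi-polynomial hardness of decisional Diffie--Hellman (DDH) modulo a safe prime, of quadratic residuosity (QR), or of decisional composite residuosity (DCR).
\end{theorem}

The formal statements are Theorems~\ref{thm:fhe} and~\ref{thm:bp}. Note that fake coins are coins on which decryption returns a message other than the claimed one. They therefore lie in a set of negligible measure, and our task is to show that no efficient coercer notices. We do this in two steps. In an ideal experiment, where the strings that the sender disowns are truly random, the fake coins are exactly uniform. We then pass to the real experiment by indistinguishability.

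\subsection{Related Work}

Canetti, Dwork, Naor and Ostrovsky~\cite{CDNO97} introduced deniable encryption, translucent sets, the parity scheme and flexible deniability. In the flexible (or multi-distributional) model, a coerced party may also lie about which algorithm she ran. O'Neill, Peikert and Waters~\cite{OPW11} protect both parties in that model. Bendlin, Nielsen, Nordholt and Orlandi~\cite{BNNO11} show that, in the standard model, non-interactive \emph{receiver} deniability with negligible detection probability is impossible. Dachman-Soled~\cite{Dac14} rules out black-box constructions of sender-deniable encryption with super-polynomial security from simulatable encryption. Her result does not apply here, since we evaluate the code of the receiver's test homomorphically. Coladangelo, Goldwasser and Vazirani~\cite{CGV22} study a related notion in which encryption is a quantum algorithm.

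The scheme of Sahai and Waters~\cite{SW14} uses iO and one-way functions. Canetti, Park and Poburinnaya~\cite{CPP20} use subexponentially secure iO to build an interactive scheme in which both parties may be coerced. Obfuscation follows from combinations of subexponential assumptions that include pairings~\cite{JLS21}, but it is not known to follow from any one of our assumptions. These two schemes have features that ours lacks. The faking algorithm of~\cite{SW14} does not need the original coins, and we do not protect both parties at once.

The closest work is that of Agrawal, Goldwasser and Mossel~\cite{AGM21}. They apply bootstrapping to each string of a parity scheme and combine the results into one short ciphertext. Later papers improve the efficiency of schemes without obfuscation~\cite{ATCZ23,TWI26}, but to our knowledge none removes the polynomial dependence on $1/\delta$. Our construction differs from~\cite{AGM21} in two ways. First, their sender generates every string of a unary counter before compressing, whereas ours feeds each compressed ciphertext into a new layer. Second, their sender lies only by disowning marked strings, whereas ours also creates new marked strings at the time of coercion. This is what lets polynomially many strings support exponentially many successive lies.

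Several ingredients are due to others. Decrementing a random index comes from the parity scheme of~\cite{CDNO97}, and the ladders of Section~\ref{sec:counter} are a variant of their flexible scheme. Shortening a deniable ciphertext by homomorphic decryption comes from~\cite{AGM21}. Bootstrapping along a chain of keys is due to Gentry~\cite{Gen09}. Our contribution is the nested positional counter and its analysis.

\section{Preliminaries}

We write $\lambda$ for the security parameter of the deniable scheme and $\kappa$ for that of its building blocks. Logarithms are in base two, and adversaries are non-uniform circuits. Unless stated otherwise, a primitive or assumption is \emph{secure} if adversaries of polynomial size have negligible advantage. It is \emph{quasi-polynomially secure} if there is a constant $\eta>0$ such that, for all large $\kappa$, adversaries of size $T(\kappa)=2^{(\log\kappa)^{1+\eta}}$ have advantage at most $1/T(\kappa)$.

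\subsection{Deniability notation and definitions}

\begin{definition}[Sender-deniable encryption~\cite{CDNO97}]\label{def:deniable}
A sender-deniable public-key encryption scheme for $\mu(\lambda)$-bit messages consists of probabilistic polynomial-time algorithms $(\Gen,\Enc,\Dec,\Fake)$. Let $(\PK,\SK)\gets\Gen(1^\lambda)$, and let $r$ be a uniformly random tape for $\Enc$. We require the following.
\begin{itemize}
\item \emph{Correctness.} For every $m$, the probability that $\Dec(\SK,\Enc(\PK,m;r))\ne m$ is negligible.
\item \emph{Deniability.} An adversary receives $\PK$, chooses $m,m'\in\bits^\mu$, and then receives one of
\[
\big(\Enc(\PK,m';r),\ r\big)
\qquad\text{and}\qquad
\big(\Enc(\PK,m;r),\ \Fake(\PK,m,r,m')\big).
\]
We call these the \emph{honest} and the \emph{fake} experiment. The adversary's advantage in distinguishing them is its \emph{detection probability}. It must be negligible for every adversary of polynomial size.
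\end{itemize}
\end{definition}

Ignoring the second coordinate shows that deniability implies IND-CPA security.

\begin{definition}[Translucent set~\cite{CDNO97}]
A translucent set consists of three polynomial-time algorithms. The generator $\TGen(1^\kappa)$ outputs a public key $\tk$ and a trapdoor $\td$. The sampler $\Mark(\tk;\rho)$ maps a uniform string $\rho$ to a string in $\bits^{t}$, where $t=t(\kappa)$. The deterministic algorithm $\Test(\tk,\td,z)$ outputs a bit, and we say that $z$ \emph{passes} if this bit is $1$. For uniform $u\in\bits^t$:
\begin{itemize}
\item the error $\delta_T=\Pr[\Mark(\tk;\rho)\text{ does not pass}]+\Pr[u\text{ passes}]$ is negligible;
\item the pairs $(\tk,\Mark(\tk;\rho))$ and $(\tk,u)$ are indistinguishable.
\end{itemize}
The set is \emph{shallow} if, given $(\tk,z)$, one can compute in polynomial time a branching program for the function $\td\mapsto\Test(\tk,\td,z)$.
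\end{definition}

We use the usual decisional assumptions. LWE has dimension $\kappa$, and its modulus and modulus-to-noise ratio are sufficiently large polynomials. DDH is in the group of squares modulo a $\kappa$-bit safe prime. QR and DCR use a product of two distinct $\kappa$-bit primes, both congruent to $3$ modulo $4$ in the case of QR. The next lemma is standard, and we prove it in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:translucent}
LWE implies a translucent set. Each of DDH, QR and DCR implies a shallow translucent set. In all cases $\delta_T=2^{-\Omega(\kappa)}$, and quasi-polynomial hardness gives quasi-polynomial security.
\end{lemma}

\subsection{Homomorphic encryption notation and definitions}

\begin{definition}[Homomorphic encryption]
A homomorphic encryption scheme is an IND-CPA secure public-key scheme $(\HGen,\HEnc,\HDec)$ with an additional polynomial-time algorithm $\HEval$. Key generation takes $1^\kappa$ and a bound $1^D$, where $D=\poly(\kappa)$. For every string $s$ and every admissible program $f$ with one output bit,
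\[
\Pr\big[\HDec(\sk,\HEval(\pk,f,h;\gamma))\neq f(s)\big]\le\delta_H ,
\]
where $\delta_H$ is negligible. The probability is over the keys, the encryption $h\gets\HEnc(\pk,s)$ and the uniform coins $\gamma$. Let $\ell$ be the output length of $\HEval$. We use two kinds of schemes.
\begin{itemize}
\item In \emph{leveled FHE}, the admissible programs are polynomial-size circuits of depth at most $D$. The length $\ell$, the length of $\sk$ and the size of the decryption circuit are bounded by a polynomial in $\kappa$ that does not depend on $D$.
\item In a scheme \emph{for branching programs}, the admissible programs are branching programs of length at most $D$. The length $\ell$ is bounded by a polynomial in $\kappa$, $D$ and $|s|$, regardless of the size of the program.
\end{itemize}
\end{definition}

Programs with several output bits are evaluated and decrypted one bit at a time. We pad keys and ciphertexts to fixed lengths. We rely on the following known results.

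\begin{theorem}[\cite{BV11,BV14}]\label{thm:knownfhe}
LWE implies leveled FHE.
\end{theorem}

\begin{theorem}[\cite{IP07} for DCR; \cite{DGIMMO19} for DDH and QR]\label{thm:knownbp}
Each of DDH, QR and DCR implies homomorphic encryption for branching programs.
\end{theorem}

The reductions behind Theorem~\ref{thm:knownbp} have polynomial overhead and polynomial loss, so quasi-polynomial hardness gives quasi-polynomial security. By running $\kappa$ independent copies and decrypting by majority, we may assume that $\delta_H=2^{-\Omega(\kappa)}$.

\section{Ladders and Counter Encryption}\label{sec:counter}

We define the encryption and faking algorithms for a counter with $d$ digits in base $n$, where $n\ge2$ is a power of two. The LWE scheme uses $n=2$. We begin with the encoding used at a single level.

\begin{definition}[Ladder]
For $j\in\{0,\ldots,n-1\}$ and $x\in\bits^L$, the ladder $\Pat(j,x)$ is the binary matrix with rows $0,\ldots,n-1$ and columns $0,\ldots,L$ whose row $i$ is
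\[
(1,1,\ldots,1)\ \text{ if } i<j,\qquad
(1,x_1,\ldots,x_L)\ \text{ if } i=j,\qquad
(0,0,\ldots,0)\ \text{ if } i>j.
\]
We call the positions of this matrix \emph{cells}.
\end{definition}

The ones of $\Pat(j-1,x')$ lie in rows $0,\ldots,j-1$, and these rows of $\Pat(j,x)$ contain only ones. Hence, entry by entry,
\begin{equation}\label{eq:monotone}
\Pat(j-1,x')\le\Pat(j,x)\qquad\text{for all } j\ge1 \text{ and all } x,x'\in\bits^L .
\end{equation}

The sender will build an array $Z$ with marked strings at the ones of a ladder and blank strings at its zeros. The receiver reads it with the following procedure $\Read(\td,Z)$, whose dependence on $\tk$ we leave implicit. Start with $i=0$. For $e=\log n-1,\ldots,0$, add $2^e$ to $i$ if $Z[i+2^e,0]$ passes. Then output the results of $\Test$ on $Z[i,1],\ldots,Z[i,L]$. If the cells that pass are exactly the ones of $\Pat(j,x)$, this binary search ends at $i=j$ and the output is $x$.

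\begin{definition}[Counter encryption]\label{def:counter}
Fix lengths $L_0=\mu,L_1,\ldots,L_d$ and a distribution of public keys $\PK$ that contain a key $\tk$ of a translucent set. For each $k\in\{1,\ldots,d\}$, fix a polynomial-time map $\Comp_k(\PK,Z;\gamma)$ that sends an $n\times(L_{k-1}+1)$ array of $t$-bit strings to $\bits^{L_k}$.

A tape is a tuple $r=(r_1,\ldots,r_d)$. Its $k$th block consists of a \emph{digit} $j_k\in\{0,\ldots,n-1\}$ and the following \emph{coins}: a string $\gamma_k$ for $\Comp_k$ and, for each cell $w$, a string $\rho_{k,w}$ for $\Mark$ and a string $u_{k,w}\in\bits^t$. The \emph{counter} of $r$ is
\[
J(r)=\sum_{k=1}^d j_k\, n^{k-1}.
\]
The algorithms $\Enc$ and $\Fake$ are given in Figure~\ref{fig:scheme}.
\end{definition}

\begin{figure}[ht]
\begin{framed}
\noindent\textbf{Algorithm} $\Enc(\PK,m;r)$
\begin{enumerate}
\item Set $c_0=m$.
\item For $k=1,\ldots,d$, set $P_k=\Pat(j_k,c_{k-1})$ and
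\[
Z_k[w]=\begin{cases}\Mark(\tk;\rho_{k,w})&\text{if }P_k[w]=1,\\ u_{k,w}&\text{if }P_k[w]=0,\end{cases}
\qquad c_k=\Comp_k(\PK,Z_k;\gamma_k).
\]
\item Output $c_d$.
\end{enumerate}

\noindent\textbf{Algorithm} $\Fake(\PK,m,r,m')$
\begin{enumerate}
\item If $J(r)=0$, output a tape with all digits equal to $n-1$ and fresh uniform coins. Otherwise let $a$ be the least index with $j_a>0$, and compute $P_a$ and $Z_a$ as in $\Enc(\PK,m;r)$.
\item For $k<a$, let $r'_k$ have digit $n-1$ and fresh uniform coins. Run the first $a-1$ levels of $\Enc$ on $m'$ with these blocks, obtaining $c'_{a-1}$. (If $a=1$, then $c'_0=m'$.)
\item Set $P'=\Pat(j_a-1,c'_{a-1})$ and $E=\{w: P_a[w]=1,\ P'[w]=0\}$.
\item Let $r'_a$ have digit $j_a-1$ and the same coins as $r_a$, except that for each $w\in E$ we set $u'_{a,w}=Z_a[w]$ and choose a fresh uniform $\rho'_{a,w}$.
\item For $k>a$, set $r'_k=r_k$. Output $r'=(r'_1,\ldots,r'_d)$.
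\end{enumerate}
\end{framed}
\caption{Counter encryption}\label{fig:scheme}
\end{figure}

Since $n$ is a power of two, a tape is simply a bit string of fixed length. We write $W=\max_k n(L_{k-1}+1)$ for the largest number of cells at any level.

\subsection{Deniability of Counter Encryption}

Deniability does not depend on what the maps $\Comp_k$ compute. It needs only that the rest of the public key does not help to recognize marked strings.

\begin{definition}[Safe key]
The distribution of $\PK$ is \emph{safe} if adversaries of size $\poly(\lambda)$ distinguish $(\PK,\Mark(\tk;\rho))$ from $(\PK,u)$ with advantage negligible in $\lambda$.
\end{definition}

\begin{theorem}\label{thm:deniability}
Suppose that $\PK$ is safe and that $\kappa$, $d$, $n$, $|\PK|$ and $\max_k L_k$ are at most $\poly(\lambda)$. Then $\Enc$ and $\Fake$ run in polynomial time, and every adversary of polynomial size has detection probability at most $n^{-d}+\negl(\lambda)$.
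\end{theorem}

Let $\Fake^*$ be the \emph{ideal} faking algorithm. It is identical to $\Fake$, except that in Step~4 it chooses each $u'_{a,w}$, for $w\in E$, independently and uniformly. We use three lemmas, whose proofs are in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:consistent}
If $J(r)\ne0$, then every output $r'$ of $\Fake(\PK,m,r,m')$ satisfies $\Enc(\PK,m';r')=\Enc(\PK,m;r)$.
\end{lemma}

\begin{lemma}\label{lem:ideal}
Fix $\PK$, $m$ and $m'$. If $r$ is uniform, then $\Fake^*(\PK,m,r,m')$ is exactly uniform.
\end{lemma}

\begin{lemma}\label{lem:real}
Assume the hypotheses of Theorem~\ref{thm:deniability}. An adversary of polynomial size that receives $\PK$ and chooses $m,m'$ has negligible advantage in distinguishing $\Fake(\PK,m,r,m')$ from $\Fake^*(\PK,m,r,m')$, where $r$ is uniform and is not given to it.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:deniability}]
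The running times are clear from Figure~\ref{fig:scheme}. For deniability, consider three experiments. In each, the adversary receives $\PK$, chooses $m,m'$, and is given a pair $(c,r')$.

\noindent\textit{Experiment 0:} $r'\gets\Fake(\PK,m,r,m')$ and $c=\Enc(\PK,m;r)$. This is the fake experiment.

\noindent\textit{Experiment 1:} $r'\gets\Fake(\PK,m,r,m')$ and $c=\Enc(\PK,m';r')$. By Lemma~\ref{lem:consistent}, this differs from Experiment~0 only if $J(r)=0$, which has probability $n^{-d}$.

\noindent\textit{Experiment 2:} $r'\gets\Fake^*(\PK,m,r,m')$ and $c=\Enc(\PK,m';r')$. In Experiments~1 and~2, the ciphertext is the same efficient function of $(\PK,m',r')$. So they are indistinguishable by Lemma~\ref{lem:real}.

By Lemma~\ref{lem:ideal}, Experiment~2 is distributed exactly as the honest experiment.
\end{proof}

\section{Properties of Homomorphic Compression}\label{sec:compression}

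We now specify the public key and the compression maps. We show that (i) the key is safe, although it contains encryptions of the trapdoor, and (ii) every level computes the intended value.

\begin{definition}[Chained key]\label{def:chain}
Let $d'\ge d$ be at most $\poly(\lambda)$. Sample $(\tk,\td)\gets\TGen(1^\kappa)$ and independent homomorphic key pairs $(\pk_k,\sk_k)$ for $k=1,\ldots,d'$. Let $s_k$ be the concatenation of a fixed selection of the strings $\td,\sk_1,\ldots,\sk_{k-1}$, and let $h_k\gets\HEnc(\pk_k,s_k)$. The \emph{chained key} is
\[
\PK=(\tk,\pk_1,h_1,\ldots,\pk_{d'},h_{d'}).
\]
Given admissible programs $f_{k,Z}$ that can be computed efficiently from $(k,\tk,Z)$, we set
\[
\Comp_k(\PK,Z;\gamma)=\HEval(\pk_k,f_{k,Z},h_k;\gamma).
\]
\end{definition}

We take $d'=d$ everywhere except in Appendix~\ref{app:fhe}.

\begin{proposition}\label{prop:safe}
Suppose that adversaries of size $\poly(\lambda)$ have advantage negligible in $\lambda$ against the translucent set and against the homomorphic scheme. Then a chained key is safe.
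\end{proposition}

\begin{proof}
For $0\le i\le d'$, let $\PK^{(i)}$ be generated like $\PK$, except that $h_k$ encrypts $0^{|s_k|}$ for every $k>i$. Thus $\PK^{(d')}=\PK$.

No plaintext encrypted in $\PK^{(i)}$ or $\PK^{(i-1)}$ involves $\sk_i$. Indeed, $s_1,\ldots,s_i$ contain only $\td$ and earlier secret keys, and the later plaintexts are zero. A reduction that is given $\pk_i$ can therefore sample all other keys itself and use an IND-CPA challenge for $(s_i,0^{|s_i|})$ as $h_i$. By a hybrid argument over $i$, the keys $\PK$ and $\PK^{(0)}$ are indistinguishable.

Marked strings and uniform strings can be sampled from the public key. Moreover, $\PK^{(0)}$ can be sampled from $\tk$ without $\td$. Writing $\approx$ for indistinguishability, we obtain
\[
(\PK,\Mark(\tk;\rho))\approx(\PK^{(0)},\Mark(\tk;\rho))\approx(\PK^{(0)},u)\approx(\PK,u),
\]
where the middle step uses the security of the translucent set.
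\end{proof}

\begin{proposition}\label{prop:levels}
Fix a message $m$, and encrypt it with a chained key and a uniform tape. Except with probability $dW\delta_T+(L_1+\cdots+L_d)\delta_H$, for every $k\le d$ we have
\begin{equation}\label{eq:levels}
\Read(\td,Z_k)=c_{k-1}\qquad\text{and}\qquad\HDec(\sk_k,c_k)=f_{k,Z_k}(s_k).
\end{equation}
\end{proposition}

\begin{proof}
By a union bound, except with probability $dW\delta_T$, every string $\Mark(\tk;\rho_{k,w})$ passes and no string $u_{k,w}$ passes. In that case the cells of $Z_k$ that pass are exactly the ones of $\Pat(j_k,c_{k-1})$. This gives the first equality.

The pair $(f_{k,Z_k},s_k)$ is determined by $(\tk,\td)$, the values $(\pk_i,\sk_i,h_i,r_i)$ for $i<k$, and the part of $r_k$ other than $\gamma_k$. It is therefore independent of $(\pk_k,\sk_k)$, of the coins used to produce $h_k$, and of $\gamma_k$. Conditioned on this pair, each output bit is decrypted incorrectly with probability at most $\delta_H$. Level $k$ has at most $L_k$ output bits, and a union bound gives the second equality.
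\end{proof}

\section{Deniable Encryption from Standard Assumptions}

It remains to choose the programs $f_{k,Z}$ so that the receiver recovers the message and the lengths $L_k$ stay polynomial.

\subsection{Deniable Encryption from LWE}

With FHE, each level can decrypt all the way down to the message. The lengths then do not grow from one level to the next.

\begin{theorem}\label{thm:fhe}
Suppose that leveled FHE and translucent sets exist. Then, for every polynomial $\mu$, there is a sender-deniable public-key encryption scheme for $\mu$-bit messages (Definition~\ref{def:deniable}). In particular, such a scheme exists under LWE.
\end{theorem}

\begin{proof}
Take $\kappa=d=\lambda$ and $n=2$. Let $\Gen$ output a chained key with
\[
s_1=\td,\qquad s_k=(\td,\sk_{k-1})\quad(k\ge2),
\]
together with $\SK=\sk_d$. Use the circuits
\[
f_{1,Z}(\td)=\Read(\td,Z),\qquad
f_{k,Z}(\td,\sk)=\HDec\big(\sk,\Read(\td,Z)\big)\quad(k\ge2).
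\]
Encryption and faking are as in Figure~\ref{fig:scheme}, and $\Dec(\SK,c)=\HDec(\sk_d,c)$.

\noindent\textbf{Efficiency.} Each circuit has $\mu$ output bits, so $L_k=\mu\ell$ for all $k\ge1$ and $W\le2(\mu\ell+1)$. Each circuit consists of at most $W$ copies of $\Test$, a selection between two rows, and at most $\mu$ copies of the decryption circuit. Its size is thus bounded by a polynomial in $\lambda$ that depends neither on $k$ nor on the depth bound $D$. We take $D$ to be this polynomial. Then all the circuits are admissible, and all four algorithms run in polynomial time.

\noindent\textbf{Correctness.} By Proposition~\ref{prop:levels}, the equalities~\eqref{eq:levels} hold except with negligible probability. They give $\HDec(\sk_1,c_1)=c_0=m$ and, for $k\ge2$,
\[
\HDec(\sk_k,c_k)=\HDec\big(\sk_{k-1},\Read(\td,Z_k)\big)=\HDec(\sk_{k-1},c_{k-1}).
\]
By induction, $\HDec(\sk_d,c_d)=m$.

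\noindent\textbf{Deniability.} The key is safe by Proposition~\ref{prop:safe}. By Theorem~\ref{thm:deniability}, the detection probability is at most $2^{-\lambda}+\negl(\lambda)$.

The statement about LWE follows from Lemma~\ref{lem:translucent} and Theorem~\ref{thm:knownfhe}.
\end{proof}

The second hypothesis of the theorem is necessary. The following simple observation, for which we claim no novelty, turns the theorem into an equivalence.

\begin{corollary}
Suppose that leveled FHE exists. Then sender-deniable public-key encryption exists if and only if translucent sets exist.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:fhe}. For the other, take a deniable scheme and two distinct messages $m,m'$. Set $(\tk,\td)=(\PK,\SK)$. Let $\Mark$ output $r'=\Fake(\PK,m,r,m')$ for a uniform $r$, and let a string $z$ pass if $\Dec(\SK,\Enc(\PK,m';z))=m$.

By deniability, $(\PK,r')$ is indistinguishable from $(\PK,u)$. By correctness, a uniform string passes with negligible probability. Finally, an adversary can check whether the tape it receives encrypts $m'$ to the ciphertext it receives, and this check always succeeds in the honest experiment. Hence $\Enc(\PK,m';r')=\Enc(\PK,m;r)$ except with negligible probability. By correctness again, $r'$ passes except with negligible probability.
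\end{proof}

\subsection{Deniable Encryption from DDH, QR or DCR}

Without FHE, each level only reads its ladder, and the length grows by a factor $\ell$ per level. However, $\Read$ inspects only $\log n$ cells to find its row, so $\ell$ can be much smaller than $n$. With a large base, the range $n^d$ of the counter then grows much faster than the length $\ell^d$.

\begin{theorem}\label{thm:bp}
Suppose that there are a shallow translucent set and a homomorphic encryption scheme for branching programs, both quasi-polynomially secure and with error $2^{-\Omega(\kappa)}$. Then, for every polynomial $\mu$, there is a sender-deniable public-key encryption scheme for $\mu$-bit messages. In particular, such a scheme exists under the quasi-polynomial hardness of any one of DDH, QR and DCR.
\end{theorem}

\begin{proof}
For large $\lambda$, set
\[
d=\lceil\log\log\lambda\rceil,\qquad \kappa=\lceil\lambda^{1/d}\rceil,\qquad n=2^{\lfloor\log\lambda\rfloor}.
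\]
Then $\kappa=\omega(\log\lambda)$, and in particular $\log n\le\kappa$. Let $\Gen$ output a chained key with $s_k=\td$ for all $k$, together with $\SK=(\sk_1,\ldots,\sk_d)$. Let $f_{k,Z}(\td)=\Read(\td,Z)$. Encryption and faking are as in Figure~\ref{fig:scheme}. To decrypt, apply $\HDec$ with the keys $\sk_d,\ldots,\sk_1$ in turn.

\noindent\textbf{Efficiency.} Let the polynomial $\pi(\kappa)$ bound the size, and hence the length, of the branching program that tests a fixed string. For fixed $Z$, one output bit of $\Read(\td,Z)$ is computed by a decision tree. The tree has $n-1$ nodes that test a cell of column $0$, followed by $n$ nodes that test a cell of the required column. Every path makes $\log n+1$ tests. Replacing each node by the branching program for its test gives a branching program of size $\poly(n,\kappa)$ and length at most
\[
D=(\kappa+1)\pi(\kappa).
\]
We use this $D$ for every key. Since $D$ and $|\td|$ are polynomial in $\kappa$, there is a constant $b$ with $\ell\le\kappa^b$. Level $k$ has $L_{k-1}$ output bits, so for all $k\le d$,
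\[
L_k=\mu\ell^k\le\mu\kappa^{bd}\le\mu\,(2\lambda^{1/d})^{bd}=\mu\,2^{bd}\lambda^b=\poly(\lambda).
\]
Thus all four algorithms run in time $\poly(\lambda)$.

\noindent\textbf{Correctness.} The error in Proposition~\ref{prop:levels} is $\poly(\lambda)\cdot2^{-\Omega(\kappa)}$, which is negligible in $\lambda$. The equalities~\eqref{eq:levels} give $\HDec(\sk_k,c_k)=c_{k-1}$ for every $k$, so decryption returns $c_0=m$.

\noindent\textbf{Deniability.} Let $\eta>0$ be a constant for which both primitives are quasi-polynomially secure. Then
\[
\log T(\kappa)\ge\Big(\frac{\log\lambda}{d}\Big)^{1+\eta}=\omega(\log\lambda).
\]
So adversaries of size $\poly(\lambda)$ have advantage negligible in $\lambda$ against both primitives, and the key is safe by Proposition~\ref{prop:safe}. By Theorem~\ref{thm:deniability}, the detection probability is at most $(\lambda/2)^{-\log\log\lambda}+\negl(\lambda)$, which is negligible.

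The statement about DDH, QR and DCR follows from Lemma~\ref{lem:translucent} and Theorem~\ref{thm:knownbp}.
\end{proof}

\appendix

\section{Missing proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:consistent}]
Run $\Enc(\PK,m';r')$. Its first $a-1$ levels are those computed in Step~2 of $\Fake$, so they output $c'_{a-1}$. Its ladder at level $a$ is therefore $P'$. Let $Z'_a$ be its array at that level. By~\eqref{eq:monotone} we have $P'\le P_a$, so each cell $w$ falls in one of three cases.

\noindent\textit{Case 1:} $P'[w]=P_a[w]=1$. Then $w\notin E$, and $Z'_a[w]=\Mark(\tk;\rho_{a,w})=Z_a[w]$.

\noindent\textit{Case 2:} $P'[w]=P_a[w]=0$. Then $w\notin E$, and $Z'_a[w]=u_{a,w}=Z_a[w]$.

\noindent\textit{Case 3:} $P'[w]=0$ and $P_a[w]=1$. Then $w\in E$, and $Z'_a[w]=u'_{a,w}=Z_a[w]$.

Thus $Z'_a=Z_a$. The string $\gamma_a$ is unchanged, so both executions produce the same $c_a$. They use the same blocks at all later levels, and so they produce the same $c_d$.
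\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ideal}]
If $J(r)\ne0$, the digits change from $(0,\ldots,0,j_a,j_{a+1},\ldots,j_d)$ to $(n-1,\ldots,n-1,j_a-1,j_{a+1},\ldots,j_d)$. If $J(r)=0$, they all become $n-1$. In both cases
\[
J(r')\equiv J(r)-1\pmod{n^d}.
\]
The digits of $r'$ are thus a bijective function of the digits of $r$, and they are uniform. It remains to show that, for each fixed value of the digits of $r$, the coins of $r'$ are uniform.

This is immediate if $J(r)=0$. Otherwise the digits determine $a$, and the coins of $r'$ at levels below $a$ are uniform by construction. Condition on these coins, and also on the coins of $r$ at levels below $a$. This fixes $c_{a-1}$ and $c'_{a-1}$, and hence $P_a$, $P'$ and $E$. The coins of $r$ at levels $a,\ldots,d$ are still uniform. The algorithm $\Fake^*$ obtains the coins of $r'$ at these levels by overwriting a now fixed set of positions with fresh uniform bits. They are therefore uniform for every value of the conditioning.
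\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Marked strings can be sampled from $\PK$, and $W$ is polynomial. So safety and a hybrid argument show that, given $\PK$, a list of $W$ independent marked strings is indistinguishable from a list of $W$ independent uniform strings.

Given an adversary $\mathcal{A}$ as in the lemma, we build a distinguisher for these two lists. On input $(\PK,v_1,\ldots,v_W)$, it runs $\mathcal{A}(\PK)$ to obtain $m,m'$, and samples a uniform $r$. It then runs $\Fake(\PK,m,r,m')$ with one change. In Step~4 it numbers the cells of level $a$ from $1$ and sets $u'_{a,w}=v_w$ for each $w\in E$. It gives the resulting tape to $\mathcal{A}$ and outputs the answer.

If the $v_w$ are uniform, this tape is distributed as the output of $\Fake^*$.

Suppose that the $v_w$ are marked. If $J(r)=0$, Step~4 is not reached and nothing has changed. Otherwise, condition on $\PK$, on the view of $\mathcal{A}$ so far, on the digits of $r$, and on the coins of $r$ and $r'$ below level $a$. This fixes $E$. In the unmodified algorithm $\Fake$, the strings $\rho_{a,w}$ for $w\in E$ are then uniform and independent of all other coins. They are overwritten in $r'$, and the blocks above level $a$ are merely copied from $r$. Hence they influence $r'$ only through $u'_{a,w}=\Mark(\tk;\rho_{a,w})$. Replacing these values by the independent marked strings $v_w$ does not change the distribution of $r'$.

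The distinguisher therefore has exactly the advantage of $\mathcal{A}$, which must be negligible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:translucent}]
In each construction, a string consists of at most $\poly(\kappa)$ residues modulo a public integer $M$. We first explain how to write these as bits. Let $\tau$ exceed the maximal bit length of $M$ by $\kappa$. The sampler writes $v\in\Z_M$ as the $\tau$-bit integer $v+Mi$, with $i$ uniform in $\{0,\ldots,\lfloor2^\tau/M\rfloor-1\}$, and the test first reduces modulo $M$. These maps take uniform residues to uniform strings, and conversely, up to statistical distance $2^{-\kappa}$. All uniform choices can be made from a fixed number of random bits with error $2^{-\Omega(\kappa)}$. We ignore errors of this order below.

\noindent\textbf{LWE.} We use Regev's encryption of zero~\cite{Reg05}. Let $q$ be the modulus, let $B$ bound the noise, and let $\nu=(\kappa+1)\lceil\log q\rceil+2\kappa$. Choose the parameters so that $\nu B<q/8$. Let $\tk=(\mathbf A,\mathbf b=\mathbf A^\top\mathbf s+\mathbf e)$ with $\mathbf A\in\Z_q^{\kappa\times\nu}$, and let $\td=\mathbf s$. A marked string consists of $\kappa$ pairs $(\mathbf A\mathbf y,\mathbf b^\top\mathbf y)$ with independent uniform $\mathbf y\in\bits^\nu$. A string passes if each of its pairs $(\mathbf a,z)$ has $z-\mathbf s^\top\mathbf a$ within $q/8$ of zero modulo $q$.

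For a marked pair this difference is $\mathbf e^\top\mathbf y$, so marked strings pass. A uniform pair meets the condition with probability at most $1/2$, so a uniform string passes with probability at most $2^{-\kappa}$. For security, LWE lets us replace $\mathbf b$ by a uniform vector. By the leftover hash lemma, each pair is then $2^{-\kappa}$-close to uniform jointly with the key.

\noindent\textbf{DDH.} Let $g$ generate the squares modulo a safe prime $p$. Let $\tk=(p,g,g^s)$ and $\td=s$ for a uniform exponent $s$. A marked string is $(\pm g^y,\pm g^{sy})$, with a uniform exponent $y$ and independent uniform signs. Since $-1$ is not a square, DDH implies that this pair is indistinguishable from a uniform element of $(\Z_p^*)^2$. A pair $(z_1,z_2)$ passes if $(z_1^2)^{s}=z_2^2$. Marked pairs pass, and a uniform pair passes with probability at most $2/p$.

\noindent\textbf{QR.} Let $\tk=(N,g)$, where $g$ is a random element of Jacobi symbol $-1$. Let $\td=\varphi(N)/4$, which is odd and is the order of the group of squares. A marked string consists of $\kappa$ independent elements $g^\sigma y^2$, with $\sigma\in\bits$ and $y\in\Z_N^*$ uniform. Under QR, $y^2$ is indistinguishable from a uniform element of Jacobi symbol $1$, so $g^\sigma y^2$ is indistinguishable from a uniform unit.

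For a unit $z$, let $\tilde z$ be whichever of $z$ and $z/g$ has Jacobi symbol $1$. A string passes if each of its elements $z$ is a unit with $\tilde z^{\,\td}=1$. This holds exactly when each $\tilde z$ is a square. Marked strings pass, and a uniform string passes with probability at most $2^{-\kappa}$.

\noindent\textbf{DCR.} Let $\tk=N$ and $\td=\varphi(N)$. A marked string is $y^N\bmod N^2$ for a uniform unit $y$, and its pseudorandomness is the DCR assumption. An element $z$ passes if $z^{\td}\equiv1\pmod{N^2}$. The elements that pass are exactly the $\varphi(N)$ units that are $N$th powers. Marked strings pass, and a uniform string passes with probability less than $1/N$.

\noindent\textbf{Shallowness.} In the last three constructions, after checks that do not involve $\td$, the test is a conjunction of at most $\kappa$ conditions $\alpha^{\td}\equiv\beta\pmod M$. Here $\alpha$, $\beta$ and $M$ can be computed from $\tk$ and the tested string. Precompute $\alpha_i=\alpha^{2^i}\bmod M$. In terms of the bits $\td_i$ of the trapdoor, the condition becomes
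\[
\prod_i\alpha_i^{\td_i}\equiv\beta\pmod M.
\]
Iterated integer multiplication and integer division have circuits of logarithmic depth that can be constructed in polynomial time~\cite{BCH86}. Hence so does the test, as a function of $\td$. Barrington's theorem~\cite{Bar89} converts such a circuit into a branching program of polynomial size in polynomial time.

All the reductions above have polynomial overhead and loss, and statistical error $2^{-\Omega(\kappa)}$. So they preserve quasi-polynomial security, possibly with a smaller $\eta$.
\end{proof}

\section{Applications}

We give two consequences of our results. The first concerns computing on deniable ciphertexts, and the second concerns coercion of the receiver.

\subsection{Deniable Fully Homomorphic Encryption}\label{app:fhe}

Deniable FHE~\cite{AGM21} is sender-deniable encryption in which anyone can evaluate circuits on ciphertexts and obtain a compact encryption of the result. In the leveled version, key generation receives a bound on the depth of these circuits.

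\begin{corollary}
Under LWE, there is a leveled deniable FHE scheme with negligible detection probability and polynomial-time algorithms.
\end{corollary}

\begin{proof}
Extend the key of Theorem~\ref{thm:fhe} by one more link, with $s_{d+1}=\sk_d$, and give $\sk_{d+1}$ to the receiver. Let the depth bound of the new key be the required circuit depth plus the depth of the decryption circuit. To evaluate a circuit $C$ on ciphertexts $c^{(1)},\ldots,c^{(N)}$, run $\HEval$ under $\pk_{d+1}$ on $h_{d+1}$ and the circuit
\[
\sk\mapsto C\big(\HDec(\sk,c^{(1)}),\ldots,\HDec(\sk,c^{(N)})\big).
\]
Tag the result as an evaluated ciphertext. It has $\ell$ bits per output bit, apart from the tag. Except with negligible probability, it decrypts under $\sk_{d+1}$ to the value of $C$ on the plaintexts. The extended key is a chained key with $d'=d+1$, so Proposition~\ref{prop:safe} and Theorem~\ref{thm:deniability} still apply.
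\end{proof}

\subsection{Receiver Deniability}

A protocol is \emph{receiver-deniable} if the receiver can produce fake coins for any message $m'$ such that the transcript and these coins are indistinguishable from the transcript and receiver's coins of an honest execution on $m'$. Negligible detection probability is impossible with two messages~\cite{BNNO11}. The role-reversal transformation of~\cite{CDNO97}, applied to our schemes, achieves it with three.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:fhe} or Theorem~\ref{thm:bp}, there is a three-message receiver-deniable protocol with negligible detection probability.
\end{corollary}

\begin{proof}
The party holding $m$ generates and sends $\PK$. The receiver picks a uniform $x\in\bits^\mu$ and replies with $\Enc(\PK,x;r)$. The first party decrypts and sends $y=x\oplus m$. We ignore the negligible probability of a decryption error.

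To claim that the message was $m'$, the receiver reveals $x'=y\oplus m'$ and $\Fake(\PK,x,r,x')$. The string $x'$ is uniform, and $x=x'\oplus m\oplus m'$. By deniability for the pair $(x,x')$, the coercer's view is indistinguishable from
\[
\big(\PK,\ \Enc(\PK,x';r),\ x'\oplus m',\ x',\ r\big),
\]
which is its view of an honest execution on $m'$.
\end{proof}

\end{document}
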